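\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\mathrm i}
\DeclareMathOperator*{\Av}{Av}

\title{Longer times of adiabatic invariance for the FPUT chain\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
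We study the periodic Fermi-Pasta-Ulam-Tsingou (FPUT) chain in Gibbs equilibrium at low temperature $\beta^{-1}$. Grava, Maspero, Mazzuca and Ponno showed that the Toda integrals are almost conserved for times of order $\beta$, and of order $\beta^{3/2}$ when the quartic coefficient has the Toda value. In the thermodynamic limit we extend these times to $\beta^{3/2}$ and $\beta^{2}$ respectively, up to a power of $\log\beta$.

For the chain without cubic term, every linear combination of the harmonic energies is almost conserved up to the kinetic time $\beta^2$, again up to logarithms. We also find the exact asymptotics of the variance of the increments on a long time window. It is given by the linearized phonon Boltzmann operator.
\end{abstract}

{\bf Keywords:} FPUT chain, Toda integrals, adiabatic invariants, Wick polynomials, kinetic time.

\section{Introduction and Main Results}

Consider $N$ particles on a ring, with Hamiltonian
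\begin{equation}\label{fpu}
H=\sum_{j\in\Z_N}\Big(\frac{p_j^2}{2}+V(q_{j+1}-q_j)\Big),\qquad
V(r)=\frac{r^2}{2}-a\frac{r^3}{6}+b\frac{r^4}{24},\qquad a\in\{0,1\}.
\end{equation}
The choice $a=1$ gives the generic FPUT chain, and $a=0$ gives the chain with even potential. Since the experiment \cite{FPU} it is known that these systems relax very slowly at low energy. For $a=1$ the usual explanation is that $V$ is close to the potential $V_T(r)=e^{-r}+r-1$ of the integrable Toda chain. Simulations confirm that the Toda integrals drift slowly along the FPUT flow \cite{FFM,BCP}.

Few rigorous results hold when $N\to\infty$ at a fixed temperature $\beta^{-1}$; see \cite{survey} for a recent account. Following the probabilistic approach of \cite{Carati,CM}, Maiocchi, Bambusi and Carati \cite{MBC} controlled the energies of regular packets of normal modes for times of order $\beta$. Grava, Maspero, Mazzuca and Ponno \cite{GMMP} controlled the Toda integrals, for $a=1$, over times of order
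\begin{equation}\label{old}
\frac{\beta}{|b-1|+\beta^{-1/2}} .
\end{equation}
To our knowledge these are the longest times obtained so far in this regime. In both works the increment of an observable is bounded by $|t|$ times the size of its time derivative.

Here we use the oscillations of that derivative. Our main result replaces \eqref{old}, for all $N\ge\beta$, by
\begin{equation}\label{new}
\frac{\beta}{|b-1|+\beta^{-1/2}}\cdot\frac{\beta^{1/2}}{(\log\beta)^{11}} .
\end{equation}
The packets of modes considered in \cite{GMMP} are controlled over the same times.

Kinetic theory predicts that four-phonon collisions make the chain relax on the time scale $\beta^2$ \cite{LS08,GLM}. For $a=1$ and $b\neq1$ the time \eqref{new} is still shorter than this. For $a=0$ our second result reaches it up to logarithms: any combination of harmonic energies, even a single one, is almost constant for $|t|\ll\beta^2(\log\beta)^{-14}$.

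Our third result is an asymptotic formula. For $1\ll t\le\beta^{1-\delta}$ if $a=1$, and for $1\ll t\le\beta^{2-\delta}$ if $a=0$, the variance of the increments grows linearly in $t$. The rate is the quadratic form of the linearized collision operator studied by Lukkarinen and Spohn \cite{LS08}. The closest earlier result is due to Vassilev and Wu \cite{VW}. For $a=0$, with a nonlinearity vanishing like a power of $N$, they justify the first order kinetic prediction almost up to the power $2/3$ of the kinetic time. They allow data out of equilibrium, which our method does not cover.

\section{Statement of results}

\subsection{Toda integrals}

In the variables $r_j=q_{j+1}-q_j$ the equations of motion are
\begin{equation}\label{eom}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}).
\end{equation}
As in \cite{GMMP}, the phase space is $\cM=\{(p,r)\in\R^{2N}:\sum p_j=\sum r_j=0\}$. It carries the invariant probability measure $\mu$ with density proportional to $e^{-\beta H}$. We write $\la F\ra$, $\|F\|$ and $\sigma(F)$ for the mean, the $L^2$ norm and the standard deviation with respect to $\mu$. We write $F(t)$ for the composition of $F$ with the flow of \eqref{eom}. Throughout we assume
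\begin{equation}\label{well}
b>a/3 .
\end{equation}

\begin{remark}
Condition \eqref{well} says that $0$ is the only global minimum of $V$. The results of \cite{GMMP} are stated for $b>0$, but their moment bounds also use this property. For $a=1$ and $b<1/3$ the potential is, up to a linear term, a symmetric double well with $0$ strictly between the wells. The $r_j$ then do not become small as $\beta\to\infty$.
\end{remark}

Let $L$ be the symmetric periodic Jacobi matrix with $L_{jj}=-p_j$ and $L_{j,j+1}=e^{-r_j/2}$. The \emph{Toda integrals}
\[
J^{(m)}=\frac1m\operatorname{tr}L^m
\]
are conserved by \eqref{eom}, on all of $\R^{2N}$, when $V$ is replaced by $V_T$ \cite{Flaschka,Henon}. Since $J^{(1)}=0$ on $\cM$, we take $m\geq 2$. Our estimates involve the quantities
\begin{equation}\label{par}
\gamma=\begin{cases}\beta^{-1/2},&a=1,\\ \beta^{-1},&a=0,\end{cases}
\qquad T=\min(N,\gamma^{-2}),\qquad \ell=\log T,\qquad
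\Theta(t)=\ell^{7}\sqrt{|t|}+\ell^{11}\frac{|t|}{\sqrt T},
\end{equation}
and, when $a=1$,
\[
\lambda=|b-1|\beta^{-1}+\beta^{-3/2}.
\]

\begin{theorem}\label{thm:toda}
Let $a=1$ and $m\ge2$. There are $N_0,\beta_0,C>0$, depending only on $m$ and $b$, such that for $N>N_0$, $\beta>\beta_0$ and all $t\in\R$
\begin{equation}\label{main}
\sigma\big(J^{(m)}(t)-J^{(m)}\big)\le C\lambda\,\Theta(t)\,\sigma(J^{(m)}).
\end{equation}
Suppose in addition that $N\ge\beta$ and that $\delta_1,\delta_2>0$ satisfy $\delta_1\sqrt{\delta_2}\ge\beta^{-1/2}(\log\beta)^3$. Then
\begin{equation}\label{prob}
\mu\Big(|J^{(m)}(t)-J^{(m)}|>\delta_1\sigma(J^{(m)})\Big)\le C\delta_2
\quad\text{whenever}\quad
|t|\le\frac{\delta_1\sqrt{\delta_2}}{|b-1|+\beta^{-1/2}}\,\frac{\beta^{3/2}}{(\log\beta)^{11}} .
\end{equation}
\end{theorem}

Theorem 2.1 of \cite{GMMP} corresponds to \eqref{main} with $|t|$ in place of $\Theta(t)$. Thus \eqref{main} gains a diverging factor in time whenever $N,\beta\to\infty$, at any relative speed.

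\subsection{Packets of normal modes}

The harmonic energies of the travelling waves are
\[
E_k=\frac1{2N}\Big|\sum_je^{-2\pi\im jk/N}\big(r_j+e^{\im\pi k/N}p_j\big)\Big|^2,\qquad 1\le k\le N-1 .
\]
A \emph{weight} is a real, even, $2\pi$-periodic function $g$. It defines the packet
\[
\Phi_g=\sum_{k=1}^{N-1}g(\pi k/N)\,E_k .
\]
The packets of \cite{GMMP} are those for which $g$ is a cosine polynomial with even harmonics only.

\begin{theorem}\label{thm:modes}
The following bounds hold for $N>N_0$, $\beta>\beta_0$ and all $t\in\R$.
\begin{itemize}
\item[(i)] Let $a=1$ and let $g\neq0$ be a cosine polynomial. With $N_0,\beta_0,C$ depending on $g$ and $b$,
\[
\sigma(\Phi_g(t)-\Phi_g)\le C\big(\beta^{-1/2}+\lambda\Theta(t)\big)\,\sigma(\Phi_g).
\]
\item[(ii)] Let $a\in\{0,1\}$ and let $g$ be any weight. With $N_0,\beta_0,C$ depending only on $b$,
\[
\sigma(\Phi_g(t)-\Phi_g)\le C\big(\beta^{-1}+\gamma\Theta(t)\big)\,\sigma(\Phi_g).
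\]
\end{itemize}
\end{theorem}

For $a=0$ and $N\ge\beta^2$, the factor in (ii) is small as long as $|t|\ll\beta^2(\log\beta)^{-14}$.

\subsection{Exact growth of the variance}

Put $\omega(\kappa)=2\sin\kappa$. For $\bk=(\kappa_1,\dots,\kappa_d)$ and a given weight $g$ set
\[
\Omega(\bk)=\sum_i\omega(\kappa_i),\qquad \Psi(\bk)=\sum_ig(\kappa_i)\,\omega(\kappa_i).
\]
For a cosine polynomial $g$ define, with $d=4$ and $\kappa_4=\pi-\kappa_1-\kappa_2-\kappa_3$,
\begin{equation}\label{D}
\cD(g)=\frac{\pi}{24}\int_{[0,2\pi]^3}\Psi^2\,\delta(\Omega)\,\frac{d\kappa_1d\kappa_2d\kappa_3}{(2\pi)^3}.
\end{equation}
We check in Appendix \ref{app:quartic} that $0$ is a regular value of $\Omega$ on this torus, so \eqref{D} is well defined. We also check there that $\cD(g)>0$ unless $g$ is constant. By Lemma \ref{lem:toda} below, the quadratic part of $J^{(m)}$ is a packet whose weight $g_m$ is a cosine polynomial of degree $m-2$.

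\begin{theorem}\label{thm:sharp}
If $a=1$, let $Y=J^{(m)}$ and $g=g_m$. If $a=0$, let $Y=\Phi_g$ with $g$ a cosine polynomial. Fix $\delta\in(0,1)$. Along any sequence such that $\beta\to\infty$, $t\to\infty$, $t\le\gamma^{-2+\delta}$ and $N\ge\beta^{20}$,
\[
\frac{\beta^4}{Nt}\,\sigma\big(Y(t)-Y\big)^2\longrightarrow(b-a)^2\,\cD(g).
\]
\end{theorem}

Hence, for $b\neq 1$ and $m\ge3$, the term $\sqrt{|t|}$ in \eqref{main} is optimal up to logarithms. The same holds in Theorem \ref{thm:modes}(ii) for $a=0$. We do not claim that the term linear in $t$ is optimal.

\subsection{Ideas of the proof}

Let $F$ be the time derivative of the observable and $\cL$ the generator of the flow. For small $\nu>0$ we construct a polynomial $X$ such that $(\nu-\cL)X$ is very close to $F$. Up to logarithms, it satisfies $\|X\|\lesssim\nu^{-1/2}\|F\|$. Since $\mu$ is invariant, the time integral of $F$ is then at most of order $(\nu^{-1/2}+|t|\nu^{1/2})\|F\|$. The task is to take $\nu$ as small as $\gamma^2$.

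We expand in the Wick polynomials of the Gibbs measure itself. In this basis $\cL$ is the harmonic generator plus a sum of vertices, each of which replaces $l\ge1$ phonons by $k\ge1$ phonons. The key point is that every vertex carries the sum of its incoming frequencies as a factor. This factor compensates for the degeneracies of the one-dimensional dispersion law. As a result each step of the expansion costs only $\gamma\nu^{-1/2}$, up to logarithms, and we can iterate $\log T$ times.

Several tools are borrowed. Resolvent correctors go back to Kipnis and Varadhan \cite{KV}. Estimating a generator degree by degree is in the spirit of the graded sector condition \cite{SVY}. Non-Gaussian Wick polynomials were brought to kinetic theory by Lukkarinen and Marcozzi \cite{LM}. Our weighted norms and the Cauchy--Schwarz argument for the vertices are modelled on \cite{Bourgain,KPV}. Remainders are bounded through stationarity, as in \cite{Carati,CM,LS11}. The tilted product measure and the use of a local limit theorem come from \cite{MBC,GMMP}.

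Section \ref{sec:toda} identifies the quadratic part of $J^{(m)}$. Section \ref{sec:wick} sets up the Wick calculus, Section \ref{sec:var} contains the main estimates, and Section \ref{sec:proofs} proves the theorems. Three technical lemmas are proved in the appendices. From now on $N$ and $\beta$ are large and $\eps=\beta^{-1/2}$. Constants $C$ never depend on $N,\beta,t,\nu$.

\section{Structure of the Toda integrals}\label{sec:toda}

We merge the variables into a single sequence on $\Z_{2N}$ by setting $v_{2j}=r_j$ and $v_{2j-1}=p_j$. The harmonic chain becomes $\dot v_n=v_{n+1}-v_{n-1}$. Let
\[
\Gamma=\tfrac{\pi}{N}\Z/2\pi\Z,\qquad \hat v_\kappa=(2N)^{-1/2}\sum_ne^{-\im\kappa n}v_n\quad(\kappa\in\Gamma).
\]
The harmonic flow multiplies $\hat v_\kappa$ by $e^{\im\omega(\kappa)t}$. For every weight $g$ it therefore conserves
\begin{equation}\label{Q}
Q_g(v)=\frac12\sum_{\kappa\in\Gamma}g(\kappa)\,\hat v_\kappa\hat v_{-\kappa}.
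\end{equation}
We have $E_k=|\hat v_{\pi k/N}|^2$, and $\hat v_0=\hat v_\pi=0$ on $\cM$. Hence $Q_g(v)=\Phi_g$ on $\cM$.

We use the description of $L^m$ by paths from \cite{GMMP}. For $N>m$, the entry $[L^m]_{jj}$ is a sum over closed walks on $\Z$ of length $m$, starting at $j$, with steps $0,\pm1$. A rest at $i$ has weight $-p_i$, and a crossing of $\{i,i+1\}$ has weight $e^{-r_i/2}$. So $J^{(m)}$ is the sum of the $N$ translates of a fixed polynomial in $p_i,e^{-r_i}$, $|i|\le m$. Write its Taylor expansion at the origin as
\[
J^{(m)}=J^{(m)}_0+J^{(m)}_1+J^{(m)}_2+J^{(m)}_{\ge3}.
\]
By translation invariance $J^{(m)}_1$ is a combination of $\sum p_j$ and $\sum r_j$, so it vanishes on $\cM$.

\begin{lemma}\label{lem:toda}
There is a cosine polynomial $g_m$ of degree exactly $m-2$, independent of $N$, such that $J_2^{(m)}-Q_{g_m}(v)$ does not depend on $p$ and vanishes on $\cM$.
\end{lemma}

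\begin{proof}
We have $\partial_{p_j}J^{(m)}=-[L^{m-1}]_{jj}$. Its linear part comes from the walks with exactly one rest if $m$ is even, and from the walks without rests if $m$ is odd. In both cases
\[
\partial_{p_j}J_2^{(m)}=\sum_{|n|\le m-2}\hat g_n\,v_{2j-1+n}.
\]
Here $\hat g_n=\hat g_{-n}$, by reflection of the walks about $j$. The walk that goes farthest to the right gives $\hat g_{m-2}>0$. Let $g_m(\kappa)=\sum\hat g_ne^{\im n\kappa}$. Then $G=J_2^{(m)}-Q_{g_m}$ depends on $r$ only.

The function $J^{(m)}_1$ is conserved for every potential. Therefore the quadratic terms of the Toda conservation law say that $J^{(m)}_2$ is conserved by the harmonic flow. It follows that $\sum_j(p_{j+1}-p_j)\partial_{r_j}G=0$ for all $p$. Thus $G$ is constant, hence zero, on $\{\sum r_j=0\}$.
\end{proof}

\section{Averaging and Wick polynomials}\label{sec:wick}

\subsection{The product measure}

By \eqref{well}, the function $W(z)=\beta V(\eps z)$ satisfies $W\ge z^2/C$. Also $|W-z^2/2|\le C\gamma(1+z^4)$. Hence, for complex $|\xi|\le4$,
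\[
Z(\xi):=\int e^{\xi z-W(z)}dz=\sqrt{2\pi}\,e^{\xi^2/2}\,(1+O(\gamma)).
\]
By Cauchy's estimate, $(\log Z)'$ has a real zero $\xi_0=O(\gamma)$. The probability density $e^{\xi_0z-W(z)}/Z(\xi_0)$ thus has mean zero. Let $c^2$ be the mean of $V''(\eps z)$ under this density, with $c>0$. Let $\rho=e^{-U}$ be the density of $x=cz$, and let $\Lambda(\xi)=\log\int e^{\xi x}\rho\,dx$. Then
\begin{equation}\label{rho}
c=1+O(\eps^2),\qquad \rho(x)\le Ce^{-x^2/C},\qquad \Lambda'(0)=0,\qquad \Lambda(\xi)=\frac{\xi^2}{2}+O(\gamma)\quad(|\xi|\le2).
\end{equation}
Moreover $U''(x)=c^{-2}V''(\eps x/c)$ has mean one, so
\begin{equation}\label{U}
U''(x)=1+\tau_1x+\tau_2\big(x^2-\Lambda''(0)\big),\qquad \tau_1=-\frac{a\eps}{c^3},\qquad \tau_2=\frac{b\eps^2}{2c^4}.
\end{equation}
Both $\tau_1$ and $\tau_2$ are $O(\gamma)$.

We pass to the variables $x_j=cr_j/\eps$ and $y_j=p_j/\eps$. By \eqref{eom}, observables evolve according to $\dot F=c\,\cL F$, where
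\[
\cL=\sum_j\Big((y_{j+1}-y_j)\partial_{x_j}+U'(x_j)D_j\Big),\qquad D_j=\partial_{y_j}-\partial_{y_{j+1}} .
\]
Let $\mu_0$ be the product measure under which each $x_j$ has density $\rho$ and each $y_j$ is a standard Gaussian. Its mean and $L^2$ norm are denoted by $\la\cdot\ra_0$ and $\|\cdot\|_0$. The measure $\mu$ is $\mu_0$ conditioned on $\sum x_j=\sum y_j=0$. We call the pair $(x_j,y_j)$ the \emph{site} $j$.

\begin{lemma}\label{lem:meas}
(i) Let $F=\sum_\alpha F_\alpha$ be a finite sum of continuous functions in $L^2(\mu_0)$, each depending on at most $d\le N/4$ sites. Suppose that for each $\alpha$ at most $\Delta$ of the $F_{\alpha'}$ fail to be $\mu_0$-orthogonal to $F_\alpha$. Then, with $C$ independent of $d$ and $\Delta$,
\[
\|F\|^2\le C\,4^d\Delta\sum_\alpha\|F_\alpha\|_0^2 .
\]
(ii) Let $F$ be a product of a bounded number of polynomials of bounded degree and coefficients, each depending on a single site. Suppose that these sites are distinct, and that $s$ of the factors have zero $\mu_0$-mean. Then $|\la F\ra-\la F\ra_0|\le CN^{-1/2}$ and $|\la F\ra|\le CN^{-s/2}$.
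\end{lemma}

The proof is in Appendix \ref{app:meas}. Suppose that each $h_j$ is continuous and depends only on the sites within a fixed distance of $j$. Applying (i) to $h_j-\la h_j\ra_0$ gives
\begin{equation}\label{local}
\sigma\Big(\sum_jh_j\Big)\le C\sqrt N\max_j\|h_j\|_0 .
\end{equation}
In particular, Taylor's formula and the Gaussian bound in \eqref{rho} yield
\begin{equation}\label{J3}
\sigma(\beta J^{(m)}_{\ge3})\le C\eps\sqrt N .
\end{equation}

\subsection{The generator in the Wick basis}

Set $u_{2j}=x_j$, $u_{2j-1}=y_j$ and $z_\kappa=\hat u_\kappa$. From now on $Q_g$ stands for $Q_g(u)$. A homogeneous polynomial of degree $d$ can be written in two ways:
\[
f=\sum_{|\alpha|=d}f_\alpha u^\alpha=\sum_{\bk\in\Gamma^d}\hat f(\bk)\,z_{\bk},\qquad z_{\bk}=z_{\kappa_1}\cdots z_{\kappa_d},
\]
with a symmetric kernel $\hat f$. As $u\mapsto z$ is unitary, we have
\begin{equation}\label{norm}
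|f|^2:=\sum_{\bk}|\hat f(\bk)|^2=\sum_\alpha\frac{\alpha!}{d!}|f_\alpha|^2 .
\end{equation}
For example, $|Q_g|^2=\frac14\sum_{\kappa\in\Gamma}g(\kappa)^2$.

The \emph{Wick map} $\cW$ is the inverse, on polynomials, of the map $f\mapsto\int f(\cdot+u')\,d\mu_0(u')$. It acts on a monomial one variable at a time. It replaces $y_j^k$ by the $k$-th Hermite polynomial and $x_j^k$ by $A_k(x_j)$, where
\[
\sum_{k\geq0} A_k(x)\frac{\xi^k}{k!}=e^{\xi x-\Lambda(\xi)} .
\]
For $k\ge1$ these factors have mean zero. If $f$ is a quadratic form, then $\cW f-f$ is constant.

\begin{lemma}\label{lem:wick}
There is $C_1\ge2$ such that $\|\cW f\|\le(C_1d)^d|f|$ for every homogeneous $f$ of degree $1\le d\le N/4$.
\end{lemma}

\begin{proof}
Cauchy's estimate on $|\xi|=1$ gives $|A_k(x)|\le Ck!\,e^{|x|}$, and the same bound for the Hermite polynomials. Hence $\|\cW u^\alpha\|_0\le C^d\alpha!$. Two polynomials $\cW u^\alpha$ and $\cW u^{\alpha'}$ are $\mu_0$-orthogonal unless they involve the same set of sites. At most $\binom{3d-1}{d}\le8^d$ monomials of degree $d$ involve a given set. Lemma \ref{lem:meas}(i) now gives $\|\cW f\|^2\le C^d\sum\alpha!^2|f_\alpha|^2\le C^dd!^2|f|^2$.
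\end{proof}

Multiplication by a polynomial $P(x_j)$ transforms according to
\begin{equation}\label{mult}
\cW^{-1}P(x_j)\cW=\sum_{k\ge0}x_j^k\,P_k(\partial_{x_j}),\qquad
P_k(\xi)=\frac1{k!}\int P^{(k)}(x)\,e^{\xi x-\Lambda(\xi)}\rho(x)\,dx .
\end{equation}
Indeed, applied to the generating function $e^{\xi x_j}$, both sides give $e^{\xi x_j}\int P(x_j+x)e^{\xi x-\Lambda(\xi)}\rho(x)\,dx$. Similarly $\cW^{-1}y_j\cW=y_j+\partial_{y_j}$. Define
\[
\cL_0=\sum_j\Big((y_{j+1}-y_j)\partial_{x_j}+x_jD_j\Big),\qquad
B_{kl}=\sum_jx_j^k\,\partial_{x_j}^{\,l-1}D_j\quad(k,l\ge1).
\]
The operator $\cL_0$ generates the harmonic flow, so $\cL_0z_{\bk}=\im\Omega(\bk)z_{\bk}$.

\begin{lemma}\label{lem:gen}
On polynomials, $\cL\cW=\cW(\cL_0+B)$, where
\[
B=\sum_{\substack{1\le k\le3,\ l\ge1\\ k+l\ge3}}w_{kl}B_{kl},\qquad
|w_{kl}|\le\begin{cases}C\gamma,&k+l\le4,\\ C\gamma^2,&k+l\ge5,\end{cases}
\]
and $C$ does not depend on $l$. Moreover $w_{21}=\tau_1/2$ and $w_{31}=\tau_2/3$.
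\end{lemma}

\begin{proof}
Apply \eqref{mult} with $P=U'$. Integration by parts gives $P_0(\xi)=\xi$. The resulting term $\partial_{x_j}D_j$ cancels the term $-D_j\partial_{x_j}$ produced by $\cW^{-1}(y_{j+1}-y_j)\cW=y_{j+1}-y_j-D_j$. By \eqref{U} and \eqref{rho}, for $|\xi|\le1$,
\begin{align*}
P_1&=1+\tau_1\Lambda'+\tau_2\big(\Lambda''+\Lambda'^2-\Lambda''(0)\big)=1+\tau_1\xi+\tau_2\xi^2+O(\gamma^2),\\
P_2&=\tau_1/2+\tau_2\Lambda'=\tau_1/2+\tau_2\xi+O(\gamma^2),\qquad P_3=\tau_2/3 .
\end{align*}
Write $P_k=\sum_{l\ge1}w_{kl}\xi^{l-1}$. Then $w_{11}=1$ exactly, and this term completes $\cL_0$. Cauchy's estimate bounds the other coefficients.
\end{proof}

We need the vertices $B_{kl}$ in Fourier variables. We have
\[
x_j=\frac1{\sqrt{2N}}\sum_\kappa e^{2\im j\kappa}z_\kappa,\quad
\partial_{x_j}=\frac1{\sqrt{2N}}\sum_\kappa e^{-2\im j\kappa}\partial_{z_\kappa},\quad
D_j=\frac{\im}{\sqrt{2N}}\sum_\kappa e^{-2\im j\kappa}\omega(\kappa)\partial_{z_\kappa}.
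\]
For $K\in\Gamma$ let $\Gamma_k(K)=\{\bk\in\Gamma^k:\sum\kappa_i\equiv K \bmod\pi\}$. This set has $2(2N)^{k-1}$ elements. Summing over $j$ and symmetrizing in the $l$ derivatives, we get
\begin{equation}\label{vertex}
B_{kl}=\frac{\im}{2l}(2N)^{1-\frac{k+l}2}\sum_{K\bmod\pi}\ \sum_{\bk\in\Gamma_k(K)}\ \sum_{\bk'\in\Gamma_l(K)}\Omega(\bk')\,z_{\bk}\,\partial_{z_{\kappa'_1}}\!\cdots\partial_{z_{\kappa'_l}} .
\end{equation}
Since $\partial_{z_\kappa}Q_g=g(\kappa)z_{-\kappa}$ and $g\omega$ is odd, we also have
\begin{equation}\label{BQ}
\partial_{x_j}D_jQ_g=0,\qquad
B_{k1}Q_g=-\frac{\im\,(2N)^{(1-k)/2}}{2(k+1)}\sum_{\bk\in\Gamma_{k+1}(0)}\Psi(\bk)\,z_{\bk}.
\end{equation}

\subsection{Time derivatives of the observables}

By \eqref{BQ}, $B_{kl}Q_g=0$ for $l\ge2$. Since $\cL_0Q_g=0$, Lemma \ref{lem:gen} gives
\begin{equation}\label{Qdot}
\dot Q_g=c\,\cW\Big(\frac{\tau_1}2B_{21}Q_g+\frac{\tau_2}3B_{31}Q_g\Big).
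\end{equation}
The Toda integrals satisfy a similar formula with smaller coefficients.

\begin{lemma}\label{lem:Jdot}
Let $a=1$. Then
\[
\beta\dot J^{(m)}=\sum_{k=1}^4\lambda_k\,\cW B_{k1}Q_{g_m}+G,\qquad \sigma(G)\le C\lambda\eps\sqrt N,
\]
where $\lambda_1=O(\lambda)$, $\lambda_3=(b-1)\eps^2/6$ and $\lambda_2,\lambda_4=O(\eps^3)$.
\end{lemma}

\begin{proof}
Subtracting the Toda conservation law, we find
\[
\dot J^{(m)}=\sum_j(V'-V_T')(r_j)\,(\partial_{p_j}-\partial_{p_{j+1}})J^{(m)} .
\]
Let $P(x)=\frac{b-1}6\eps^2x^3+\frac1{24}\eps^3x^4$. Taylor's formula, Lemma \ref{lem:toda} and $c=1+O(\eps^2)$ give
\[
(V'-V_T')(r_j)=\eps\big(P(x_j)+O(\eps^4)\big),\qquad
(\partial_{p_j}-\partial_{p_{j+1}})J^{(m)}=\eps\big(D_jQ_{g_m}+O(\eps)\big).
\]
Here $O(\eps^s)$ is a function of the sites $|i-j|\le m+1$ bounded by $C\eps^s\exp\big(C\sum_i(|x_i|+|y_i|)\big)$, the sum running over those sites. As $\eps^3\le\lambda$, the bound \eqref{local} shows that $G=\beta\dot J^{(m)}-\sum_jP(x_j)D_jQ_{g_m}$ has the stated size.

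The function $D_jQ_{g_m}$ is linear, so it is fixed by $\cW$, and it does not contain $x_j$. By \eqref{mult},
\[
P(x_j)D_jQ_{g_m}=\sum_{k=0}^4\lambda_k\,\cW\big(x_j^kD_jQ_{g_m}\big),\qquad \lambda_k=\frac1{k!}\int P^{(k)}\rho\,dx .
\]
The term $k=0$ disappears after summation, because $\sum_jD_j=0$. The claims on the $\lambda_k$ follow since $\rho$ has mean zero.
\end{proof}

\section{Bounds on the Variance}\label{sec:var}

\subsection{Estimates of the vertices}

Let $1/N\le\nu\le1$ and $\ell_\nu=\log(2/\nu)$. For homogeneous $f$ set
\[
|f|_\pm^2=\sum_{\bk}\big(\nu+|\Omega(\bk)|\big)^{\pm1}|\hat f(\bk)|^2 .
\]
The harmonic resolvent $R=(\nu-\cL_0)^{-1}$ divides the kernel by $\nu-\im\Omega$. Therefore
\begin{equation}\label{R}
|Rf|_+\le\sqrt2\,|f|_- .
\end{equation}
Small divisors enter only through the averages
\[
I_k(K,E)=\Av_{\bk\in\Gamma_k(K)}\frac1{\nu+|E+\Omega(\bk)|}.
\]

\begin{lemma}\label{lem:div}
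For $K\in\Gamma$ and $|E|\le10$ we have $I_4(K,E)\le C\ell_\nu^3$. Moreover, if $k,l\ge1$ and $3\le k+l\le4$, then
\[
E^2\,I_k(K,E)\,I_l(K,E)\le C\ell_\nu^2/\nu .
\]
\end{lemma}

The proof is in Appendix \ref{app:div}. The next proposition is the central estimate of the paper.

\begin{proposition}\label{prop:vertex}
Let $f$ be homogeneous of degree $d$. Then, with $C$ independent of $d$,
\begin{align}
|B_{kl}f|_-&\le2d^{\,l}\nu^{-1}|f|_+&&\text{for all }k,l\ge1,\label{v1}\\
|B_{kl}f|_-&\le Cd^{\,l}\ell_\nu\,\nu^{-1/2}|f|_+&&\text{if }3\le k+l\le4.\label{v2}
\end{align}
Moreover, with $C$ independent of the weight $g$,
\begin{equation}\label{v3}
|B_{k1}Q_g|_-\le C\ell_\nu^{3/2}|Q_g|\quad(1\le k\le4),\qquad |RB_{11}Q_g|\le C|Q_g| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $d\ge l$. By \eqref{vertex}, the polynomial $B_{kl}f$ is represented by the non-symmetric kernel
\[
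(\bk,\bk'')\longmapsto\frac{d!}{(d-l)!}\,\frac{\im}{2l}(2N)^{1-\frac{k+l}2}\sum_{\bk'\in\Gamma_l(K)}\Omega(\bk')\hat f(\bk',\bk''),\qquad \bk\in\Gamma_k(K),\ \bk''\in\Gamma^{d-l}.
\]
Symmetrization does not increase the weighted norm, because the weight is symmetric.

Fix $K$ and $\bk''$, and put $E=\Omega(\bk'')$. By the Cauchy--Schwarz inequality, the squared modulus of the sum over $\bk'$ is at most
\[
2(2N)^{l-1}\,\tilde I_l(K,E)\sum_{\bk'\in\Gamma_l(K)}\big(\nu+|E+\Omega(\bk')|\big)|\hat f(\bk',\bk'')|^2,
\qquad \tilde I_l:=\Av_{\Gamma_l(K)}\frac{\Omega^2}{\nu+|E+\Omega|}.
\]
The sum over $\bk\in\Gamma_k(K)$ of the weight $(\nu+|E+\Omega(\bk)|)^{-1}$ equals $2(2N)^{k-1}I_k(K,E)$. The powers of $N$ cancel. Summing over $K$ and $\bk''$, we obtain
\begin{equation}\label{CS}
|B_{kl}f|_-^2\le\frac{d^{\,2l}}{l^2}\,\sup_{K,E}\big(I_k\tilde I_l\big)\,|f|_+^2 .
\end{equation}
The trivial bounds $I_k\le1/\nu$ and $\tilde I_l\le4l^2/\nu$ give \eqref{v1}.

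Let now $k,l\le4$, so that $|\Omega|\le8$. If $|E|>10$, both $I_k$ and $\tilde I_l$ are bounded. If $|E|\le10$, the inequality $\Omega^2\le2(E+\Omega)^2+2E^2$ gives $\tilde I_l\le C+2E^2I_l$. Hence $I_k\tilde I_l\le C/\nu+2E^2I_kI_l$, and Lemma \ref{lem:div} proves \eqref{v2}.

To prove \eqref{v3}, note that $|Q_g|_+=\sqrt\nu\,|Q_g|$. The cases $k=2,3$ then follow from \eqref{v2}. The case $k=4$ follows from \eqref{CS} and $I_4\tilde I_1\le C\ell_\nu^3/\nu$. For $k=1$ we use \eqref{BQ}. The set $\Gamma_2(0)$ consists of the pairs $(\kappa,-\kappa)$ and $(\kappa,\pi-\kappa)$. On the former $\Psi=0$, and on the latter $\Psi=\frac12(g(\kappa)+g(\pi-\kappa))\,\Omega$. This gives both bounds on $B_{11}Q_g$.
\end{proof}

\subsection{Upper bounds along the flow}

Assume now that
\begin{equation}\label{range}
\ell^9/T\le\nu\le1 .
\end{equation}
Since $T$ is large, this implies $\nu\ge1/N$, $\ell_\nu\le\ell$ and $\gamma\nu^{-1/2}\le\ell^{-9/2}$. Put $d_*=\lceil3\ell\rceil$, which is at most $N/4$, and $M=C_1d_*$. For a polynomial $f=\sum_{d\ge1}f_d$ with homogeneous parts $f_d$, define
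\[
[f]_\pm=\sum_{d\geq1}M^d|f_d|_\pm .
\]
If $\deg f\le d_*$, then $\nu\le\nu+|\Omega|\le3d_*$ on all its kernels. Lemma \ref{lem:wick} then gives
\begin{equation}\label{Wpm}
\|\cW f\|\le\nu^{-1/2}[f]_+,\qquad \|\cW f\|\le(3d_*)^{1/2}[f]_- .
\end{equation}

\begin{proposition}\label{prop:corr}
There is $C_2>0$ such that, under \eqref{range}, the number $\eta=C_2\ell^4\gamma\nu^{-1/2}$ is at most $1/2$ and the following holds. For every polynomial $f$ of degree at most $5$ without constant term, there are polynomials $X$ and $X'$ with
\[
\cW f=(\nu-\cL)X+X'
\]
and
\[
\|X\|\le3\nu^{-1/2}[f]_-,\qquad \|X-\cW Rf\|\le3\eta\,\nu^{-1/2}[f]_-,\qquad \|X'\|\le\eta\,\nu^{1/2}[f]_- .
\]
\end{proposition}

\begin{proof}
The operator $B_{kl}$ changes the degree by $k-l$ and never produces a constant term. For $k\le3$ and $d\le d_*$ we have $d^{\,l}M^{k-l}\le M^32^{-l}$. Let $h$ have degree at most $d_*$ and no constant term. Lemma \ref{lem:gen}, Proposition \ref{prop:vertex} and \eqref{R} give
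\[
[BRh]_-\le CM^3\big(\gamma\ell\nu^{-1/2}+\gamma^2\nu^{-1}\big)[h]_-\le\eta\,[h]_-
\]
for a suitable $C_2$. Also $\eta\le C_2\ell^{-1/2}\le1/2$, because $T$ is large.

Let $q=\lceil\ell\rceil$ and define
\[
\chi=\sum_{i=0}^{q-1}R(BR)^if,\qquad \chi'=(BR)^qf .
\]
All the degrees involved are at most $5+2q\le d_*$. The sum telescopes to $(\nu-\cL_0-B)\chi=f-\chi'$. Furthermore
\[
[\chi]_+\le3[f]_-,\qquad[\chi-Rf]_+\le3\eta[f]_-,\qquad[\chi']_-\le2^{1-q}\eta[f]_- .
\]
Take $X=\cW\chi$ and $X'=\cW\chi'$, and apply Lemma \ref{lem:gen} and \eqref{Wpm}. For the bound on $X'$, note that $2^{-q}\le T^{-\log2}$ and $\log2>1/2$. Hence $(3d_*)^{1/2}2^{1-q}\le T^{-1/2}\le\nu^{1/2}$.
\end{proof}

\begin{corollary}\label{cor:int}
For every weight $g$, every $1\le k\le4$ and every $t\in\R$,
\[
\Big\|\int_0^t(\cW B_{k1}Q_g)(s)\,ds\Big\|\le C\,\Theta(t)\,|Q_g| ,
\]
with $C$ independent of $g$.
\end{corollary}

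\begin{proof}
Let $f=B_{k1}Q_g$. Lemma \ref{lem:wick} and \eqref{v3} with $\nu=1$ give $\|\cW f\|\le C|Q_g|$. This settles the case $|t|\le1$.

For $|t|\ge1$ choose $\nu=\max(1/|t|,\ell^9/T)$. By Proposition \ref{prop:corr},
\[
\int_0^t(\cW f)(s)\,ds=\frac{X-X(t)}{c}+\int_0^t(\nu X+X')(s)\,ds .
\]
Since $\mu$ is invariant, the norm of the right side is at most
\[
C\big(\nu^{-1/2}+|t|\nu^{1/2}\big)[f]_-\le C\big(|t|^{1/2}+\ell^{9/2}|t|T^{-1/2}\big)[f]_- .
\]
Finally, \eqref{v3} gives
\begin{equation}\label{source}
[B_{k1}Q_g]_-\le CM^5\ell^{3/2}|Q_g|\le C\ell^{13/2}|Q_g| ,
\end{equation}
and the claim follows.
\end{proof}

\subsection{Lower bounds on the variance}

\begin{lemma}\label{lem:low}
For every weight $g$ we have $\sigma(\beta\Phi_g)^2\ge\frac12\sum_{k=1}^{N-1}g(\pi k/N)^2$. For $m\ge2$ we have $\sigma(\beta J^{(m)})\ge\sqrt N/C$.
\end{lemma}

\begin{proof}
The argument is close to the one in \cite[Section 5.2]{GMMP}. Let $\hat p_k$ and $\hat r_k$ be the unitary Fourier coefficients on $\Z_N$. Put $g_k^\pm=\frac12\big(g(\pi k/N)\pm g(\pi-\pi k/N)\big)$. Then
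\[
\Phi_g=\frac12\sum_{k=1}^{N-1}g_k^+\big(|\hat r_k|^2+|\hat p_k|^2\big)+\sum_{k=1}^{N-1}g_k^-e^{\im\pi k/N}\hat p_k\overline{\hat r_k}.
\]
Under $\mu$, the vector $p$ is Gaussian with covariance $\beta^{-1}$ on $\{\sum p_j=0\}$, and it is independent of $r$. The variance of $\Phi_g$ given $r$ is therefore
\[
\frac1{2\beta^2}\sum_k(g_k^+)^2+\frac1\beta\sum_k(g_k^-)^2|\hat r_k|^2 .
\]
The $r_j$ are exchangeable and sum to zero, so $\la|\hat r_k|^2\ra=\frac N{N-1}\la r_0^2\ra$. This is at least $1/(2\beta)$, by Lemma \ref{lem:meas}(ii) and \eqref{rho}. Averaging over $r$ proves the first claim. The second follows from the first, Lemma \ref{lem:toda} and \eqref{J3}.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:toda}}

We have $|Q_{g_m}|\le C\sqrt N$ and $\eps\le T^{-1/2}$. Lemma \ref{lem:Jdot}, Corollary \ref{cor:int} and the invariance of $\mu$ give
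\begin{equation}\label{Jinc}
\beta\,\sigma\big(J^{(m)}(t)-J^{(m)}\big)\le C\lambda\sqrt N\big(\Theta(t)+\eps|t|\big)\le C\lambda\sqrt N\,\Theta(t).
\end{equation}
Together with Lemma \ref{lem:low}, this proves \eqref{main}.

If $N\ge\beta$, then $T=\beta$. Put $\delta=\delta_1\sqrt{\delta_2}$. The condition on $t$ in \eqref{prob} reads $\lambda\ell^{11}|t|\beta^{-1/2}\le\delta$. It implies
\[
\lambda^2\ell^{14}|t|\le\delta\lambda\beta^{1/2}\ell^3\le C\delta\beta^{-1/2}\ell^3\le C\delta^2 .
\]
Thus $\lambda\Theta(t)\le C\delta$. The increment has mean zero, so Chebyshev's inequality yields \eqref{prob}. \qed

\subsection{Proof of Theorem \ref{thm:modes}}

(i) Since $g_m$ has degree exactly $m-2$, the weight $g$ is a finite combination $\sum_m\alpha_mg_m$. On $\cM$ we then have
\[
\Phi_g=\sum_m\alpha_m\big(J^{(m)}-J^{(m)}_{\ge3}\big)+\text{const}.
\]
The claim follows from \eqref{Jinc}, \eqref{J3} and Lemma \ref{lem:low}.

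(ii) The values $g(0)$ and $g(\pi)$ do not affect $\Phi_g$, so we set them to zero. Lemma \ref{lem:low} then reads $\sigma(\beta\Phi_g)\ge|Q_g|$. On $\cM$, the function $\beta\Phi_g$ is obtained from $Q_g$ by replacing each $x_j$ with $x_j/c$. By \eqref{norm} and Lemma \ref{lem:wick},
\begin{equation}\label{PhiQ}
\sigma(\beta\Phi_g-Q_g)\le C\eps^2|Q_g| .
\end{equation}
By \eqref{Qdot} and Corollary \ref{cor:int}, $\|Q_g(t)-Q_g\|\le C\gamma\Theta(t)|Q_g|$. These three bounds give the claim. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

We need the following computation, which is carried out in Appendix \ref{app:quartic}.

\begin{lemma}\label{lem:quartic}
Let $g$ be a cosine polynomial. If $\beta\to\infty$, $\nu\to0$ and $N\nu^{10}\to\infty$, then
\[
\frac\nu N\,\|\cW RB_{31}Q_g\|^2\longrightarrow18\,\cD(g).
\]
\end{lemma}

Along the given sequence $T=\gamma^{-2}$. We use Lemma \ref{lem:Jdot} if $a=1$, and \eqref{Qdot} with \eqref{PhiQ} if $a=0$. In both cases
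\begin{equation}\label{red}
\beta^2\big(Y(t)-Y\big)=\int_0^tF(s)\,ds+G_t,\qquad F=\cW f,\qquad f=\sum_{k=1}^4\tilde\lambda_kB_{k1}Q_g .
\end{equation}
The coefficients satisfy $\tilde\lambda_1=O(1)$, $\tilde\lambda_3\to(b-a)/6$ and $\tilde\lambda_2,\tilde\lambda_4=O(\gamma)$. The error satisfies
\[
\sigma(G_t)\le C\sqrt N(1+\gamma t)=o(\sqrt{Nt}).
\]
The same bound holds for $\|G_t\|$, because $Y(t)-Y$ and $F$ both have mean zero. To see the latter, write $\cW B_{k1}Q_g=\sum_jA_k(x_j)D_jQ_g$. The terms containing a variable $y_i$ have mean zero. The coefficients of the $x_i$ in $D_jQ_g$ sum to zero by translation invariance, and that of $x_j$ vanishes. So the remaining terms have total mean zero by exchangeability.

We now regard $\cL$ as the generator of the unitary group $F\mapsto F(t/c)$ on $L^2(\mu)$. Polynomials belong to its domain. Fix $s>0$ and take $\nu=s/(ct)$. Then \eqref{range} holds eventually, $N\nu^{10}\to\infty$, and $\eta=O(\ell^4\gamma^{\delta/2})$. The operator $(\nu-\cL)^{-1}$ has norm at most $1/\nu$. Hence Proposition \ref{prop:corr} and \eqref{source} give
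\[
\sqrt\nu\,\big\|(\nu-\cL)^{-1}F-\cW Rf\big\|\le4\eta[f]_-=o(\sqrt N).
\]
By \eqref{v3}, \eqref{R} and Lemma \ref{lem:wick}, the terms with $k\ne3$ contribute at most $C(\sqrt\nu+\gamma\ell^{3/2})\sqrt N$ to $\sqrt\nu\|\cW Rf\|$. Put $\cD_*=(b-a)^2\cD(g)$. Lemma \ref{lem:quartic} then yields
\begin{equation}\label{abel}
\frac\nu N\,\|(\nu-\cL)^{-1}F\|^2\longrightarrow\frac{\cD_*}2 .
\end{equation}

It remains to pass from the resolvent to the time integral. Take the spectral measure of $-\im\cL$ in the vector $F/\sqrt N$. Let $\mathfrak m$ be $ct$ times its image under $\xi\mapsto ct|\xi|$. Then \eqref{abel} says that, for every $s>0$,
\[
\int\frac{s}{s^2+\zeta^2}\,d\mathfrak m(\zeta)\longrightarrow\frac{\cD_*}{\pi}\int_0^\infty\frac{s}{s^2+\zeta^2}\,d\zeta .
\]
The functions $(1+\zeta^2)/(s^2+\zeta^2)$ span a dense subspace of $C([0,\infty])$. Indeed, differentiating in $s^2$ at $s=1$ produces all powers of $(1+\zeta^2)^{-1}$. Therefore $d\mathfrak m/(1+\zeta^2)$ converges weakly on $[0,\infty]$ to $\pi^{-1}\cD_*\,d\zeta/(1+\zeta^2)$, which has no mass at infinity. The function $4(1+\zeta^2)\zeta^{-2}\sin^2(\zeta/2)$ is bounded and continuous on $[0,\infty)$. We conclude that
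\[
\frac c{Nt}\Big\|\int_0^tF(s)\,ds\Big\|^2=\int\frac{4\sin^2(\zeta/2)}{\zeta^2}\,d\mathfrak m(\zeta)\longrightarrow\frac{\cD_*}\pi\int_0^\infty\frac{4\sin^2(\zeta/2)}{\zeta^2}\,d\zeta=\cD_* .
\]
Since $c\to1$, the theorem follows from \eqref{red}. \qed

\appendix

\section{Proof of Lemma \ref{lem:meas}}\label{app:meas}

Let $\varphi(\zeta)$, $\zeta\in\R^2$, be the characteristic function of one site under $\mu_0$. As $\beta\to\infty$, the density $\rho$ tends to the standard Gaussian pointwise, and it obeys \eqref{rho}. Hence there is $\zeta_0>0$ such that, uniformly for large $\beta$,
\[
|\varphi(\zeta)|\le e^{-|\zeta|^2/4}\ \ (|\zeta|\le\zeta_0),\qquad |\varphi(\zeta)|\le1-1/C\ \ (|\zeta|\ge\zeta_0),\qquad \int|\varphi|^2\le C .
\]
It follows that, for fixed $s\ge0$ and large $n$ and $\beta$,
\begin{equation}\label{llt}
\int\min(1,|\zeta|)^s|\varphi|^n\,d\zeta\le Cn^{-1-s/2},\qquad \int\varphi^n\,d\zeta\ge\frac1n .
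\end{equation}
For the second bound, rescale $\zeta$ by $\sqrt n$. Dominated convergence then shows that $n\int\varphi^n\to2\pi$ as $n,\beta\to\infty$.

(i) Let $\rho_n$ be the density of the sum of $n$ independent sites. Let $S$ be a set of $\lfloor N/2\rfloor$ sites. The marginal of $\mu$ on $S$ has density
\[
\rho_{N-|S|}\Big(-\sum_{j\in S}(x_j,y_j)\Big)\Big/\rho_N(0)
\]
with respect to the marginal of $\mu_0$. By Fourier inversion and \eqref{llt}, this density is at most $C$.

Now choose $S$ uniformly at random. Let $S_\alpha$ be the set of sites of $F_\alpha$. Since $|S_\alpha|\le d\le N/4$, the probability that $S_\alpha\subset S$ is
\[
\pi_\alpha=\prod_{i=0}^{|S_\alpha|-1}\frac{\lfloor N/2\rfloor-i}{N-i}\ge4^{-d}.
\]
Put $F_S=\sum_{\alpha:\,S_\alpha\subset S}F_\alpha/\pi_\alpha$. Then $F=\mathbb E_SF_S$ pointwise, and $F_S$ depends only on the sites in $S$. Therefore
\[
\|F\|^2\le\mathbb E_S\|F_S\|^2\le C\,\mathbb E_S\|F_S\|_0^2\le C\Delta\sum_\alpha\pi_\alpha^{-1}\|F_\alpha\|_0^2 .
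\]

(ii) Let $f_1,\dots,f_q$ be the factors, and put $\varphi_i(\zeta)=\la f_i(x,y)\,e^{\im\zeta\cdot(x,y)}\ra_0$. Fourier inversion gives
\[
\la F\ra=\int\varphi_1\cdots\varphi_q\,\varphi^{N-q}\,d\zeta\Big/\int\varphi^N\,d\zeta .
\]
We have $|\varphi_i-\la f_i\ra_0\,\varphi|\le C\min(1,|\zeta|)$. Both claims now follow from \eqref{llt}. \qed

\section{Proof of Lemma \ref{lem:div}}\label{app:div}

Let $\cI_k(K,E)$ be the integral of $(\nu+|E+\Omega|)^{-1}$ over $(\kappa_1,\dots,\kappa_{k-1})\in[0,2\pi]^{k-1}$, with $\kappa_k=K-\sum_{i<k}\kappa_i$. Since $\nu\ge1/N$, moving the $\kappa_i$ by $O(1/N)$ changes the integrand by a bounded factor. Hence, for $2\le k\le4$,
\[
I_k(K,E)\le C\big(\cI_k(K,E)+\cI_k(K+\pi,E)\big).
\]
For $\xi$ in a bounded set we will use the elementary inequality
\begin{equation}\label{poisson}
\frac1{\nu+|\xi|}\le C\int_\nu^2\frac{h}{h^2+\xi^2}\,\frac{dh}h .
\end{equation}

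\paragraph{Two phonons.}
We have $\omega(\kappa)+\omega(K-\kappa)=A\cos(\kappa-K/2)$ with $A=4\sin(K/2)$. Also
\[
\int_0^{2\pi}\frac{h\,d\phi}{h^2+(E+A\cos\phi)^2}\le\Big|\int_0^{2\pi}\frac{d\phi}{E+\im h+A\cos\phi}\Big|=\frac{2\pi}{|(E+\im h)^2-A^2|^{1/2}} .
\]
With \eqref{poisson} this gives, for $|E|\le12$,
\begin{equation}\label{I2}
\cI_2(K,E)\le\frac{C\ell_\nu}{\sqrt{(\nu+|E-A|)(\nu+|E+A|)}} .
\end{equation}

\paragraph{Three phonons.}
We claim that
\begin{equation}\label{I3}
\sin^2K\;\cI_3(K,E)\le C\ell_\nu^2 .
\end{equation}
Assume $\sin K\ne0$. We have $\cI_3(K,E)=\int\cI_2(K-\kappa,E+\omega(\kappa))\,d\kappa$. By \eqref{I2},
\[
\cI_3\le C\ell_\nu\int_0^{2\pi}\frac{d\kappa}{\sqrt{\nu^2+|P(\kappa)|}},\qquad P=v^2-2+2\cos\phi,
\]
where $s=\sin\kappa$, $v=E/2+s$ and $\phi=K-\kappa$.

At a given $\kappa$ put $\varrho=\max(|P|,|P'|,|P''|)$, which is bounded by a constant. Differentiation gives
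\[
\cos\phi=1-\frac{v^2}2+\frac P2,\qquad \sin\phi=-v\cos\kappa+\frac{P'}2,\qquad P+P''=v^2-2vs-2s^2 .
\]
Inserting the first two identities in $\cos^2\phi+\sin^2\phi=1$, and using the third, we find
\[
v^2(v^2-4s^2)=O(\varrho),\qquad v^2-2vs-2s^2=O(\varrho).
\]
These two forms have no common real zero except the origin. By homogeneity, $v^4+s^4\le C(\varrho+\varrho^2)\le C\varrho$. Hence $|\sin K|\le|s|+|\sin\phi|\le C\varrho^{1/4}$. So $\varrho\ge\varrho_0:=\sin^4K/C$ at every $\kappa$.

The function $P$ is a trigonometric polynomial of degree two. Thus, for $h<\varrho_0$, the set $\{|P|\le h\}$ is covered by a bounded number of arcs on which $|P'|\ge\varrho_0$ or $|P''|\ge\varrho_0$. Its measure is at most $C\big(h/\varrho_0+\sqrt{h/\varrho_0}\big)\le C\sqrt{h/\varrho_0}$. The last bound is trivial for $h\ge\varrho_0$. Summing over dyadic $h$ between $\nu^2$ and $C$ gives $\int(\nu^2+|P|)^{-1/2}d\kappa\le C\ell_\nu\varrho_0^{-1/2}$. This proves \eqref{I3}.

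\paragraph{Four phonons.}
Group the phonons in two pairs. In terms of the Bessel function $\mathsf J_0$,
\[
\int e^{\im s\Omega}\,d\kappa_1d\kappa_2d\kappa_3=(2\pi)^2\int_0^{2\pi}\mathsf J_0\Big(4s\sin\frac{K'}2\Big)\,\mathsf J_0\Big(4s\sin\frac{K-K'}2\Big)\,dK' .
\]
We use $|\mathsf J_0(\xi)|\le C(1+|\xi|)^{-1/2}$ and the Cauchy--Schwarz inequality. For $s\geq0$ they bound the modulus of this integral by $C\log(2+s)/(1+s)$. Next, $h/(h^2+\xi^2)=\operatorname{Re}\int_0^\infty e^{-hs+\im s\xi}ds$. So \eqref{poisson} gives
\[
\cI_4\le C\ell_\nu\int_0^\infty e^{-\nu s}\,\frac{\log(2+s)}{1+s}\,ds\le C\ell_\nu^3 .
\]

\paragraph{The products.}
By \eqref{I2}, for $E\neq0$,
\begin{equation}\label{I2b}
I_2\le C\ell_\nu\max_A\Big(|E|\,\big(\nu+\big||E|-A\big|\big)\Big)^{-1/2},\qquad A\in\big\{4|\sin\tfrac K2|,\ 4|\cos\tfrac K2|\big\}.
\end{equation}
In particular $E^2I_2^2\le C\ell_\nu^2/\nu$.

It remains to bound $E^2I_1I_k$ for $k=2,3$. Let $w=|\omega(K)|$, so that $I_1\le(\nu+||E|-w|)^{-1}$. If $|E|\ge2w$, then $E^2I_1\le C$ and $I_k\le1/\nu$, which suffices.

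Assume $|E|<2w$. For $k=3$ we combine $I_1\le1/\nu$ with $E^2I_3\le C\ell_\nu^2$, which follows from \eqref{I3}. For $k=2$, both values of $A$ satisfy $A^2-w^2=A^4/16$. Hence $A-w\ge A^3/32\ge w^3/32$, and
\[
\big(\nu+\big||E|-w\big|\big)\big(\nu+\big||E|-A\big|\big)^{1/2}\ge\nu\,(A-w)^{1/2}\ge\nu\,w^{3/2}/6 .
\]
By \eqref{I2b} we get $E^2I_1I_2\le C\ell_\nu|E|^{3/2}\nu^{-1}w^{-3/2}\le C\ell_\nu/\nu$. \qed

\section{Proof of Lemma \ref{lem:quartic}}\label{app:quartic}

Let $h=\sqrt\nu\,RB_{31}Q_g$. It is a real quartic form, invariant under translations of the sites.

\paragraph{The kernel.}
By \eqref{BQ},
\[
\frac{24\,|h|^2}{N}=\frac32\Av_{\Gamma_4(0)}\frac{\nu\,\Psi^2}{\nu^2+\Omega^2}.
\]
Up to an error $O(\nu^{-2}/N)$, the average is the mean of two normalized integrals. One is over the torus $\sum\kappa_i=0$ and the other over the torus $\sum\kappa_i=\pi$.

On the first torus we have
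\[
\sum_{i=1}^4\sin n\kappa_i=4\prod_{1\le i<j\le3}\sin\frac{n(\kappa_i+\kappa_j)}2 .
\]
Since $g\omega$ is a sine polynomial, this gives $|\Psi|\le C|\Omega|$. The first integral is thus $O(\nu)$.

On the second torus $0$ is a regular value of $\Omega$. Indeed, at a critical point all $\cos\kappa_i$ are equal, so $\kappa_i=\pm\kappa$ for some $\kappa$. If also $\Omega=0$, then either the signs cancel or $\sin\kappa=0$. In both cases $\sum\kappa_i\equiv0 \bmod 2\pi$, which is excluded. Hence $\nu/(\nu^2+\Omega^2)\to\pi\delta(\Omega)$ on this torus, and
\begin{equation}\label{hlim}
24\,|h|^2/N\longrightarrow18\,\cD(g).
\end{equation}

\paragraph{Comparison with the Gibbs norm.}
We show that $\|\cW h\|^2=24|h|^2+o(N)$. Together with \eqref{hlim}, this proves the lemma.

Write $R=\int_0^\infty e^{-\nu s}e^{s\cL_0}ds$. The operator $e^{s\cL_0}$ substitutes $\sum_{i\in\Z}\mathsf J_i(2s)u_{n+i}$ for $u_n$. The identities $\sum_i\mathsf J_i(2s)^2=1$ and $\sum_ii^2\mathsf J_i(2s)^2=2s^2$ imply $\sum_i|\mathsf J_i(2s)|\le C(1+s)^{1/2}$. The moduli of the coefficients of $B_{31}Q_g$ sum to $O(N)$. Hence $\sum_\alpha|h_\alpha|\le CN\nu^{-5/2}$. By translation invariance, the same sum restricted to the monomials involving a given site is at most $C\nu^{-5/2}$.

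Fourier inversion and Lemma \ref{lem:div} give $|h_\alpha|\le C\sqrt\nu\,I_4(0,0)=o(1)$, uniformly in $\alpha$. Remove from $h$ the $5N$ monomials that involve a single site, and call the result $h'$. Then $|h-h'|=o(\sqrt N)$, and $\|\cW(h-h')\|=o(\sqrt N)$ by Lemma \ref{lem:wick}.

Expand $\|\cW h'\|^2-\|\cW h'\|_0^2$ over pairs of monomials and apply Lemma \ref{lem:meas}(ii). A pair without common sites has at least four centered factors. Such pairs contribute at most $CN^{-2}\cdot N^2\nu^{-5}$ in total. The other pairs contribute at most $CN^{-1/2}\cdot N\nu^{-5}$. Both quantities are $o(N)$.

Finally, the $\mu_0$-Gram matrix of the $\cW u^\alpha$ with $|\alpha|=4$ is block diagonal, with blocks of bounded size. As $\beta\to\infty$ the blocks tend to their Gaussian values $\operatorname{diag}(\alpha!)$. By \eqref{norm}, $\|\cW h'\|_0^2=(24+o(1))|h'|^2$. \qed

\paragraph{Positivity of $\cD(g)$.}
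Collisional invariants are classified in \cite[Theorem 2.2]{LS08}. For smooth functions there is a short direct argument. Suppose $\cD(g)=0$ and put $\psi=g\omega$. Then $\Psi$ vanishes on the regular surface $\{\sum\kappa_i=\pi,\ \Omega=0\}$. So at each point of it there are Lagrange multipliers $\alpha_1,\alpha_2$ with $\psi'(\kappa_i)=\alpha_1\cos\kappa_i+\alpha_2$ for $i=1,\dots,4$.

The point $(0,\pi,\kappa,-\kappa)$ lies on the surface for every $\kappa$. There the multipliers are determined by $\psi'(0)$ and $\psi'(\pi)$, so they do not depend on $\kappa$. Since $\psi$ is odd and periodic, we get $\psi=\alpha_1\sin\kappa$. Thus $g$ is constant.

\end{document}
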